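\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lossless linearization]{Lossless linearization of turnstile
streaming algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Turnstile streaming algorithms are known to be equivalent to linear
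sketches up to a constant factor in the number of bits: by a theorem of
Jiang, Liu and Yu, an algorithm with $s$ states which is correct on streams
of polynomial length can be replaced by a sketch with $s^{O(1)}$ states. We
show that $(1+\eps)s$ states suffice, so that nonlinearity saves less than
one bit. For final vectors in $\{-M,\dots,M\}^n$, the failure probability
passes from $\delta_0$ to $(1+\eps)\delta_0+\delta$, and the streams used have
length polynomial in $n$, $M$, $1/\eps$ and $\log(1/\delta)$. The factor
$1+\eps$ cannot be removed. The main tool is a quantitative Kronecker theorem
with an asymptotically sharp constant and polynomial dependence on the
dimension. As an application we determine the leading constant in the
turnstile space complexity of the second frequency moment. This complexity is
$r\log M\pm O(\log n)$ bits, where the integer $r$ is given explicitly in
terms of the accuracy and the confidence.
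\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:intro}

For positive integers $n$ and $M$ we write $\cX_M=\{-M,\dots,M\}^n$. The
Euclidean norm is denoted by $|\cdot|$, the distance from a real number to
$\Z$ by $\|\cdot\|$, and $\log$ is taken to base $2$. A \emph{stream} is a
word $w=u_1\cdots u_L$ in the letters $0,\pm e_1,\dots,\pm e_n\in\Z^n$. Its
\emph{frequency vector} is $\ba(w)=u_1+\cdots+u_L$. Given a state space with
$s$ elements, an initial state $m(0)$ and an output set $\cY$, consider the
system
\begin{equation}\label{system}
\left\{\begin{array}{rcl}
m(t)&=&A_t(m(t-1),u_t),\qquad t=1,\dots,L,\\
\text{output}&=&C(m(L)),
\end{array}\right.
\end{equation}
where the maps $A_t$ and $C$ are arbitrary. An \emph{algorithm with $s$
states for streams of length $L$} is a probability distribution on such
systems, and it is said to use $\log s$ bits. (Distributions on systems are
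taken to be discrete.) Thus random bits are not charged, and the dependence
on $t$ allows a fresh coin toss at each update. The letter $0$ only pads
shorter streams; an algorithm whose update rule does not depend on time
ignores it.

A \emph{problem} assigns to each $x\in\cX_M$ a set $f(x)\subset\cY$ of
admissible outputs. This covers approximation and promise problems. An
algorithm \emph{solves $f$ with error $\delta_0$} if, on each stream $w$ with
$\ba(w)\in\cX_M$, its output lies in $f(\ba(w))$ with probability at least
$1-\delta_0$.

A \emph{linear sketch} is a random pair $(\phi,g)$, where
$\phi\colon\Z^n\to G$ is a homomorphism into a finite abelian group and
$g\colon G\to\cY$ is any map. Its \emph{size} is the largest value taken by
$|G|$. It is the special case of \eqref{system} in which
\[
m(0)=0,\qquad A_t(m,u)=m+\phi(u),\qquad C=g .
\]
The updates now commute and the output $g(\phi(\ba(w)))$ depends only on the
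frequency vector. Consequently a sketch works on streams of every length, and
the states produced by different streams can be added. The next theorem
summarizes what is known about replacing a general system \eqref{system} by
one of this kind.

\begin{theorem}\label{T:known}
Suppose that a problem is solved by an algorithm using $S$ bits.
\begin{enumerate}
\item If the algorithm is correct on streams of arbitrary length, then the
problem has a linear sketch with a comparable number of bits
\cite{LNW,AHLW}.
\item If in addition the algorithm is deterministic, then the problem has a
linear sketch with $S$ bits \cite{KP}.
\item If the algorithm is correct on streams of a suitable length polynomial
in $n$ and $M$, then the problem has a linear sketch with $O(S)$ bits
\cite{JLY}.
\end{enumerate}
\end{theorem}

Part (1), due to Li, Nguyen and Woodruff and extended by Ai, Hu, Li and
Woodruff, builds on work of Ganguly \cite{Ganguly} and uses streams of at
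least doubly exponential length. Part (2), due to Kallaugher and Price, uses
streams of length exponential in $S$ for general problems. The same authors
showed that some condition on the length is needed: on streams of linear
length a nonlinear algorithm can use exponentially fewer bits than any
sketch. Part (3), due to Jiang, Liu and Yu, is the closest predecessor of the
present paper. It was preceded by results for updates in a finite group
\cite{KMSY,HLY}.

In terms of states, part (3) replaces $s$ by $s^{O(1)}$. It leaves open
whether, on streams of polynomial length, nonlinearity can save a fixed
fraction of the memory. It also cannot transfer a lower bound together with
its leading constant. Our main result shows that the loss can be removed.

\begin{theorem}\label{T:main}
There is an absolute constant $C_0$ with the following property. Let
$0<\eps,\delta\le\frac12$ and
\begin{equation}\label{defB}
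B=\big\lceil C_0\,nM\,\eps^{-1}\ln(1/\delta)\big\rceil,\qquad L\ge B^{61}.
\end{equation}
For each algorithm with $s$ states for streams of length $L$ there is a linear
sketch $(\phi,g)$ of size at most $(1+\eps)s$ such that:
\begin{enumerate}
\item For each $x\in\cX_M$ there is a random stream $w_x$ with $\ba(w_x)=x$,
independent of the algorithm, such that for all $E\subset\cY$
\[
\PP\big(g(\phi(x))\in E\big)\le
(1+\eps)\,\PP\big(\text{the output on $w_x$ lies in $E$}\big)+\delta .
\]
\item If the algorithm solves a problem with error $\delta_0$, then the sketch
solves it with error $(1+\eps)\delta_0+\delta$. For a problem on nonnegative
vectors, the algorithm need only be correct on streams all of whose prefixes
have nonnegative frequency vectors.
\item If $\delta_0=0$ and $\delta<(2M+1)^{-n}$, then some single pair
$(\phi,g)$ is correct on all of $\cX_M$.
\end{enumerate}
\end{theorem}

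The overhead is thus at most $\log(1+\eps)$ bits. The length does not depend on
$s$, and it is polynomial in $\log(1/\delta)$, so exponentially small error and
zero error are covered at polynomial length. By comparison, the
high-confidence norm lower bounds in \cite{JLY} assume length at least
polynomial in $1/\delta$. Examples \ref{E:parity} and \ref{E:counter} show that
polynomial dependence on $1/\eps$ and on $M$ is necessary. We have not
optimized the exponent $61$. As in \cite{LNW,JLY}, we prove that the sketch
exists and do not compute it efficiently.

We apply Theorem \ref{T:main} to the problem of Alon, Matias and Szegedy
\cite{AMS} of estimating $|x|^2$ within a factor $1\pm\eta$. The order of
magnitude of its space complexity is known \cite{KNW,JW,JLY}, and the sharp
constant is known for the target dimension in the Johnson--Lindenstrauss lemma
\cite{BGK}. Theorem \ref{T:F2} shows that the number of bits is
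$r\log M\pm O(\log n)$, where $r$ is the least number of Gaussian samples from
which a variance can be estimated with the given accuracy and confidence. This
is an asymptotic formula whenever $n\to\infty$ and $\log M/\log n\to\infty$.

The outer structure of the proof comes from Hosseini, Lovett and Yaroslavtsev
\cite{HLY}. One feeds the algorithm many independent random blocks, conditions
on the states between the blocks, and studies the resulting convolution by
Fourier analysis. The use of Gaussian blocks in $\Z^n$, and the aim of placing
the large Fourier coefficients near a finite group, come from \cite{JLY}. The
new ingredient is Theorem \ref{T:kron}, which produces such a group with
essentially the least possible order. Its proof uses two terms of the
canonical filtration of a lattice \cite{Stuhler,Grayson}, a device also used
to bound Gaussian sums in \cite{RS}. The multiplicative error bound comes from
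the Bernoulli part decomposition of local limit theory \cite{McDonald}.

Section \ref{S:lattice} concerns lattices only. Subsection \ref{S:mass} bounds
Gaussian sums by covolumes, and Subsection \ref{S:bohr} deduces the Kronecker
theorem. Section \ref{S:stream} returns to streams. Almost invariance of
convolutions is treated for one shift in Subsection \ref{S:one} and for a
lattice of shifts in Subsection \ref{S:many}. Theorem \ref{T:main} is proved in
Subsection \ref{S:sketch}, and Subsection \ref{S:F2} contains the application.

\section{The lattice setting}\label{S:lattice}

\subsection{Gaussian mass and covolumes of sublattices}\label{S:mass}

For a lattice $\cL$ in a Euclidean space, the covolume $\covol\cL$ and the dual
lattice $\cL^*$ are taken in the span of $\cL$, and $\covol\{0\}=1$. An
\emph{$\cL$-subspace} is a subspace $U$ spanned by vectors of $\cL$, and
$\cL/U$ denotes the orthogonal projection of $\cL$ onto $U^\perp$. We use the
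following standard facts.

Only finitely many $\cL$-subspaces $U$ have $\covol(\cL\cap U)$ below a given
bound. The dual of $\cL\cap U$ is the orthogonal projection of $\cL^*$ onto
$U$. If $U'$ is the $\cL$-subspace spanned by $U$ and a nonzero vector
$p\in\cL/U$, then
\begin{equation}\label{extend}
\covol(\cL\cap U')\le |p|\covol(\cL\cap U).
\end{equation}
If $w_1,\dots,w_v\in(\cL\cap U)^*$ are linearly independent, then their
orthogonal complement $U'$ in $U$ is an $\cL$-subspace and
\begin{equation}\label{cut}
\covol(\cL\cap U')\le |w_1|\cdots|w_v|\covol(\cL\cap U).
\end{equation}

For a discrete set $X$ put $\rho(X)=\sum_{x\in X}e^{-\pi|x|^2}$. Poisson
summation gives (see \cite{Banaszczyk}), for $w$ in the span of $\cL$ and
$t\ge1$,
\begin{equation}\label{poisson}
\rho(\cL)=\frac{\rho(\cL^*)}{\covol\cL},\qquad
\rho(\cL+w)\le\rho(\cL),\qquad
\rho(\cL)\le t^{\operatorname{rank}\cL}\rho(t\cL).
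\end{equation}
Applying the middle inequality to each coset of $\cL\cap U$, we get
\begin{equation}\label{split}
\rho(\cL)\le\rho(\cL\cap U)\,\rho(\cL/U).
\end{equation}

In this section $D$ is a positive integer, $0<\eps<1$, and
\begin{equation}\label{defa}
a=\sqrt{D+\ln(1/\eps)} .
\end{equation}

\begin{lemma}\label{L:sparse}
If $\cL$ has rank at most $D$ and all its nonzero vectors have length at least
$a$, then $\rho(\cL)\le1+\eps$.
\end{lemma}

\begin{proof}
Balls of radius $a/2$ about the lattice points are disjoint. Hence for $i\ge1$
at most $(2i+3)^D\le5^{iD}$ lattice points have length less than $(i+1)a$.
Therefore $\rho(\cL)-1\le\sum_{i\ge1}(5^De^{-\pi a^2})^i$. This is at most
$\eps$, since $5^De^{-\pi a^2}\le\eps/2$.
\end{proof}

The next result compares $\rho(\cL)$ with a single covolume. The loss is
exponential only in the distance from $\dim U$ to a dimension $n$ which we may
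prescribe.

\begin{proposition}\label{P:mass}
Let $\cL$ be a lattice of rank $D$ and let $n$ be an integer. Then there is an
$\cL$-subspace $U$ such that
\[
\rho(\cL)\covol(\cL\cap U)\le(1+\eps)^3a^{6|\dim U-n|}.
\]
\end{proposition}

\begin{proof}
Let $U_1$ minimize $a^{\dim U}\covol(\cL\cap U)$ over all $\cL$-subspaces. Let
$U_2$ minimize $a^{-\dim U}\covol(\cL\cap U)$ over those containing $U_1$. Put
$j=\dim U_2-\dim U_1$, so that
\begin{equation}\label{U12}
\covol(\cL\cap U_2)\le a^j\covol(\cL\cap U_1).
\end{equation}
By \eqref{extend}, \eqref{cut} and minimality, the nonzero vectors of
\[
(\cL\cap U_1)^*,\qquad \cL/U_1,\qquad \cL/U_2
\]
have length at least $a$, $1/a$ and $a$ respectively. Lemma \ref{L:sparse} and
\eqref{poisson} then give
\[
\rho(\cL\cap U_1)\le\frac{1+\eps}{\covol(\cL\cap U_1)},\qquad
\rho\big((\cL\cap U_2)/U_1\big)\le(1+\eps)a^{2j},\qquad
\rho(\cL/U_2)\le1+\eps .
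\]
For the middle estimate we dilate the rank $j$ lattice
$(\cL\cap U_2)/U_1\subset\cL/U_1$ by $t=a^2$. Using \eqref{split} twice and then
\eqref{U12}, we obtain
\[
\rho(\cL)\covol(\cL\cap U_i)\le(1+\eps)^3a^{3j}\qquad(i=1,2).
\]
One of $\dim U_1$ and $\dim U_2$ differs from $n$ by at least $j/2$, and we take
$U$ to be the corresponding subspace.
\end{proof}

\subsection{Bohr sets and subgroups of finite index}\label{S:bohr}

Let $\Theta$ be a real $d\times n$ matrix. If $\Theta$ has rational entries,
then $\Theta y$ is equidistributed in a finite subgroup of $\R^d/\Z^d$, and the
density of each level set is the reciprocal of the order of that subgroup. The
following theorem is a stable version of this observation. The left side of
\eqref{density} is a smoothed density of a Bohr set.

\begin{theorem}\label{T:kron}
Let $D=n+d$, let $a$ be as in \eqref{defa}, let $0<\tau\le\frac18$, and suppose
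that
\[
R\ge 2Da^6/\tau,\qquad K\ge 2Da^6/\tau^2 .
\]
For each real $d\times n$ matrix $\Theta$ there is a subgroup
$\Lambda\subset\Z^n$ of finite index such that:
\begin{enumerate}
\item $\dist(\Theta z,\Z^d)\le3\tau|z|$ for all $z\in\Lambda$.
\item For all $y_0\in\R^n$ and $c\in\R^d$,
\begin{equation}\label{density}
R^{-n}\sum_{y\in\Z^n}e^{-\pi|y-y_0|^2/R^2}\,
e^{-\pi K^2\dist(\Theta y-c,\Z^d)^2}\le\frac{(1+\eps)^3}{[\Z^n:\Lambda]} .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
In $\R^n\oplus\R^d$ consider the lattice
\[
\cL=\{(y,\Theta y-m)\colon y\in\Z^n,\ m\in\Z^d\},
\]
whose dual is $\cL^*=\{(y,p)\colon p\in\Z^d,\ y+\Theta^{\top}p\in\Z^n\}$.
Rounding one block of coordinates after the other shows that each point of
$\R^n\oplus\R^d$ is within $\sqrt D/2$ of $\cL$ and within $\sqrt D/2$ of
$\cL^*$. Let $P$ be the orthogonal projection onto $\R^d$, and put
$\Delta(y,p)=(y/R,Kp)$ and $Q=D/\tau$. Proposition \ref{P:mass}, applied to
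$\Delta\cL$, gives an $\cL$-subspace $U$ with
\begin{equation}\label{chooseU}
\rho(\Delta\cL)\covol\big(\Delta(\cL\cap U)\big)\le(1+\eps)^3a^{6|\dim U-n|}.
\end{equation}

Choose an orthonormal basis $\{u_i\}$ of $U$ which diagonalizes the form
$|Pu|^2$. Let $f_1,\dots,f_v$ be the basis vectors with $|Pu_i|>\tau$. The map
$I-P$ is injective on the span of the others, so their number is $n-r$ for some
$r\ge0$. Thus $\dim U=n-r+v$. We shall cut $v$ dimensions from $U$ and add $r$
new ones.

\smallskip
\noindent\emph{Construction of $\Lambda$.}
Projecting points of $\cL^*$ onto $U$, we find $w_i\in(\cL\cap U)^*$ with
$|w_i-Qf_i|\le\sqrt D/2$ for $i=1,\dots,v$. For $c\in\R^v$ we have
$|\sum c_i(w_i-Qf_i)|\le\frac D2|c|$, so the $w_i$ are linearly independent. Also
$|w_i|\le2Q$. Let $U_0$ be their orthogonal complement in $U$. Then
$\dim U_0=n-r$, and \eqref{cut} gives
\[
\covol(\cL\cap U_0)\le(2Q)^v\covol(\cL\cap U).
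\]
For $u\in U_0$ we have $Q\langle u,f_i\rangle=\langle u,Qf_i-w_i\rangle$, whence
$\sum_i\langle u,f_i\rangle^2\le\tau^2|u|^2/4$. It follows that
\begin{equation}\label{flat}
|Pu|\le\tfrac32\tau|u|\qquad(u\in U_0).
\end{equation}

Next choose orthonormal vectors $g_1,\dots,g_r\in\R^n\oplus\{0\}$ which are
orthogonal to $U_0$. This is possible because $\dim U_0=n-r$. Choose
$z_i\in\cL$ with $|z_i-Qg_i|\le\sqrt D/2$, and set
\[
\cL'=(\cL\cap U_0)+\Z z_1+\cdots+\Z z_r,\qquad \Lambda=(I-P)\cL'\subset\Z^n .
\]

\smallskip
\noindent\emph{Proof of (1):}
For $u\in U_0$ and $c\in\R^r$ let $\xi=u+\sum c_iz_i$ and
$\xi_0=u+Q\sum c_ig_i$. Then $|\xi_0|^2=|u|^2+Q^2|c|^2$ and
$|\xi-\xi_0|\le\frac D2|c|\le\frac\tau2|\xi_0|$. Since $P\xi_0=Pu$, we get from
\eqref{flat}
\[
|P\xi|\le2\tau|\xi_0|,\qquad
|(I-P)\xi|\ge(1-\tfrac52\tau)|\xi_0|\ge\tfrac23|\xi_0| .
\]
Hence $\cL'$ and $\Lambda$ have rank $n$, and $|P\xi|\le3\tau|(I-P)\xi|$ for
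$\xi\in\cL'$. Each $z\in\Lambda$ is the first component of some
$\xi=(z,\Theta z-m)\in\cL'$, and (1) follows.

\smallskip
\noindent\emph{Proof of (2):}
An orthogonal projection does not increase covolume, and $|z_i|\le 2Q$. Therefore
\begin{equation}\label{index}
[\Z^n:\Lambda]\le\covol\cL'\le(2Q)^{r+v}\covol(\cL\cap U).
\end{equation}
The vectors $Pu_i$ are mutually orthogonal, and hence so are the vectors
$(I-P)u_i$ and the vectors $\Delta u_i$. Since $KR\ge1$, we have
$|\Delta u_i|\ge1/R$ for all $i$. Moreover $|\Delta f_i|\ge K\tau$. Thus
\[
\covol\big(\Delta(\cL\cap U)\big)\ge R^{-(n-r)}(K\tau)^v\covol(\cL\cap U).
\]
We substitute this into \eqref{chooseU}. Using $|\dim U-n|\le r+v$ and
$R,K\tau\ge2Qa^6$, and then \eqref{index}, we obtain
\[
R^{-n}\rho(\Delta\cL)\le
\frac{(1+\eps)^3a^{6(r+v)}}{R^r(K\tau)^v\covol(\cL\cap U)}
\le\frac{(1+\eps)^3}{(2Q)^{r+v}\covol(\cL\cap U)}
\le\frac{(1+\eps)^3}{[\Z^n:\Lambda]} .
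\]
Finally, the sum in \eqref{density} is at most
$\rho(\Delta\cL-\Delta(y_0,c))$, which is at most $\rho(\Delta\cL)$ by
\eqref{poisson}.
\end{proof}

\begin{remark}
The case $\Theta=0$, $y_0=0$, $c=0$ shows that the numerator in
\eqref{density} cannot be less than $1$. The density may be exponentially small
in $D$, while $R$ and $K$ are only polynomially large. Both features are used
below.
\end{remark}

\section{The streaming setting}\label{S:stream}

\subsection{Almost invariance of convolutions: the case of one shift}
\label{S:one}

For a positive integer $q$ let $\mathbb T_q=(q^{-1}\Z/\Z)^n$. For a probability
distribution $\sigma$ on $\Z^n$ or on $(\Z/q\Z)^n$ put
$\widehat\sigma(\theta)=\sum_y\sigma(y)e^{2\pi i\theta\cdot y}$ for
$\theta\in\mathbb T_q$. Total variation distance is denoted by $d_{\rm TV}$.

\begin{lemma}\label{L:overlap}
Let $Y$ have distribution $\sigma$ on $(\Z/q\Z)^n$, and let $z\in\Z^n$ satisfy
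\[
\sum_{\theta\in\mathbb T_q\colon\|\theta\cdot z\|>1/16}
|\widehat\sigma(\theta)|\le\frac1{50}.
\]
Then $d_{\rm TV}(Y,Y+z)\le\frac12$.
\end{lemma}

\begin{proof}
Fix $E\subset(\Z/q\Z)^n$ and put $h(u)=\PP(Y+uz\in E)$ for $u\in\Z$. Expanding
the indicator function of $E$ in characters gives
$h(u)=\sum_\theta c_\theta e^{2\pi iu\omega_\theta}$, where
$|c_\theta|\le|\widehat\sigma(\theta)|$ and $\omega_\theta\in[-\frac12,\frac12]$
represents $\theta\cdot z$. For real $u$ define
\[
h_0(u)=-\tfrac12+\sum_{|\omega_\theta|\le1/16}c_\theta e^{2\pi iu\omega_\theta}.
\]
This is a trigonometric polynomial of period $q$, and Bernstein's inequality
gives $\sup|h_0'|\le\frac\pi8\sup|h_0|$. On the integers
$|h-\frac12-h_0|\le\frac1{50}$, so $|h_0|\le0.52$ there. Hence
$\sup|h_0|\le0.52+\frac\pi{16}\sup|h_0|$, and so $\sup|h_0|\le\frac23$. We conclude
that $|h(1)-h(0)|\le\frac\pi8\cdot\frac23+\frac2{50}<\frac12$.
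\end{proof}

Adding many independent variables with this weak property gives a
multiplicative estimate with an exponentially small remainder.

\begin{lemma}\label{L:amplify}
Let $0<\eps\le\frac12$ and $T\ge40/\eps$. Let $Y_0,\dots,Y_T$ be independent
random vectors in $\Z^n$ with sum $Y$, and suppose that
$d_{\rm TV}(Y_i,Y_i+z)\le\frac12$ for $i=1,\dots,T$. Then for each
$F\colon\Z^n\to[0,1]$,
\[
\E F(Y+z)\le(1+\eps)\,\E F(Y)+2e^{-\eps^2T/200}.
\]
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the distribution of $Y_i$. The function
$\min\{\sigma_i(y),\sigma_i(y+z)\}$ has total mass at least $\frac12$. Let $\nu_i$
be its normalization. Then
\[
\sigma_i(y)\ge\tfrac14\big(\nu_i(y)+\nu_i(y-z)\big).
\]
So $Y_i$ can be generated as follows. With probability $\frac12$ we take a sample
from $\nu_i$ and add $z$ times an independent fair bit. Otherwise we sample from
the remaining mass. Let $b$ be the number of indices for which the first
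alternative occurs. Then $b$ is binomial with parameters $(T,\frac12)$, and
$Y=W+Xz$, where $X$ is binomial with parameters $(b,\frac12)$ conditionally on
$(b,W)$.

Condition on $(b,W)$ with $b\ge T/4$. For $1\le j\le b(\frac12+\frac\eps5)$,
\[
\frac{\PP(X+1=j)}{\PP(X=j)}=\frac j{b-j+1}\le\frac{1+2\eps/5}{1-2\eps/5}\le1+\eps .
\]
Since $\eps b/10\ge1$, Hoeffding's inequality gives
\[
\PP\big(X+1>b(\tfrac12+\tfrac\eps5)\big)\le e^{-\eps^2b/50}\le e^{-\eps^2T/200}.
\]
Thus, conditionally, $\E F(Y+z)\le(1+\eps)\E F(Y)+e^{-\eps^2T/200}$. It remains to
note that $\PP(b<T/4)\le e^{-T/8}$.
\end{proof}

\subsection{Almost invariance of convolutions: the case of a lattice of shifts}
\label{S:many}

In this subsection and the next, $\eps$, $\delta$ and $B$ are as in Theorem
\ref{T:main}. Each of $nM$, $1/\eps$ and $\ln(1/\delta)$ is at most $B$, and
$B\ge C_0$. Numerical inequalities between functions of $B$ are asserted for
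$C_0$ sufficiently large. We set
\[
R=B^{15},\qquad N=B^{16},\qquad \ell=B^{41},\qquad k=B^{43},\qquad q=B^{60},
\]
and note that $q^n\le2^{B^2}$.

Let $y_0=(N,\dots,N)$, and let $\gamma$ be the probability distribution on
$\{0,\dots,2N\}^n$ proportional to $e^{-\pi|y-y_0|^2/R^2}$. By Poisson summation
$\sum_{j\in\Z}e^{-\pi j^2/R^2}\ge R$, and the terms with $|j|>N$ contribute at most
$Re^{-\pi B^2}$. Hence
\begin{equation}\label{gamma}
\gamma(y)\le(1+B^{-2})R^{-n}e^{-\pi|y-y_0|^2/R^2}\qquad(y\in\Z^n).
\end{equation}

\begin{proposition}\label{P:invariance}
Let $y_1,\dots,y_k$ be independent random vectors in $\{0,\dots,2N\}^n$, with
distributions $\mu_1,\dots,\mu_k$ and sum $Y$. Suppose that $\mu_j\le A\gamma$ for
at least $\ell$ indices $j$. Then there is a subgroup $\Lambda\subset\Z^n$ such
that:
\begin{enumerate}
\item $[\Z^n:\Lambda]\le(1+\eps/3)A$.
\item For all $z\in\Lambda\cap\cX_{2M}$ and all $F\colon\Z^n\to[0,1]$,
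\[
\E F(Y+z)\le(1+\eps)\,\E F(Y)+\delta/2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J$ be a set of $\ell$ indices with $\mu_j\le A\gamma$. Put
\[
v_j(\theta)=1-|\widehat\mu_j(\theta)|^2,\qquad
\Gamma=\Big\{\theta\in\mathbb T_q\colon\sum_{j\in J}v_j(\theta)\le B^7\Big\}.
\]
As in \cite{Chang}, choose a maximal subset of $\Gamma$ whose subset sums are all
distinct. It has at most $d:=B^2$ elements, because $|\mathbb T_q|\le2^{B^2}$.
Padding with zeros, we list it as $\theta_1,\dots,\theta_d$. By maximality, each
$\theta\in\Gamma$ is a combination of the $\theta_i$ with coefficients in
$\{0,\pm1\}$.

Let $\Theta$ be a real matrix whose rows represent $\theta_1,\dots,\theta_d$. We
apply Theorem \ref{T:kron} with $B^{-2}$ in place of $\eps$, with $\tau=B^{-3}$
and with $K=R$. This is permitted, since $D\le2B^2$ and $a^2\le3B^2$ give
$2Da^6/\tau^2\le108B^{14}\le B^{15}$. Let $\Lambda$ be the resulting subgroup.

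\smallskip
\noindent\emph{Proof of (1):}
We have $\sum_{j\in J}\sum_iv_j(\theta_i)\le B^9$, so some $j\in J$ satisfies
$\sum_iv_j(\theta_i)\le B^{-32}$. If $y$ and $y'$ are independent with distribution
$\mu_j$, then
\[
v_j(\theta)=\E\big[1-\cos2\pi\theta\cdot(y-y')\big]
\ge8\,\E\|\theta\cdot(y-y')\|^2 .
\]
Fixing a suitable value of $y'$, we find $c\in\R^d$ with
$\E\dist(\Theta y-c,\Z^d)^2\le B^{-32}/8$. Now use $e^{-t}\ge1-t$, then
$\mu_j\le A\gamma$, \eqref{gamma} and \eqref{density}. This gives
\[
1-B^{-2}\le\E\,e^{-\pi K^2\dist(\Theta y-c,\Z^d)^2}
\le\frac{(1+B^{-2})^4A}{[\Z^n:\Lambda]} .
\]
Statement (1) follows, as $B^{-2}\le\eps/B$.

\smallskip
\noindent\emph{Proof of (2):}
Let $z\in\Lambda\cap\cX_{2M}$, so that $|z|\le2B$. For $\theta\in\Gamma$, part (1) of
Theorem \ref{T:kron} gives
\begin{equation}\label{annih}
\|\theta\cdot z\|\le\sum_{i=1}^d\|\theta_i\cdot z\|
\le\sqrt d\,\dist(\Theta z,\Z^d)\le\frac6B\le\frac1{16}.
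\end{equation}

Put $T=B^4$, and assign the elements of $J$ independently and uniformly to classes
$J_1,\dots,J_T$. For $\theta\notin\Gamma$, the sum $\sum_{j\in J_i}v_j(\theta)$ has
independent terms in $[0,1]$ and mean greater than $B^3$. By Chernoff's inequality
it is less than $B^3/2$ with probability at most $e^{-B^3/8}$. Since
$Tq^ne^{-B^3/8}<1$, we can fix a partition for which all these sums are at least
$B^3/2$. Let $Y_i=\sum_{j\in J_i}y_j$ have distribution $\sigma_i$, and let
$Y_0=\sum_{j\notin J}y_j$. As $|\widehat\mu_j|\le e^{-v_j/2}$, we have
\[
\sum_{\theta\notin\Gamma}|\widehat\sigma_i(\theta)|\le q^ne^{-B^3/4}\le\frac1{50}
\qquad(i=1,\dots,T).
\]
By \eqref{annih} and Lemma \ref{L:overlap}, the reductions of $Y_i$ and $Y_i+z$
modulo $q$ are at distance at most $\frac12$. Both vectors take values in
$[-2M,2Nk+2M]^n$, where reduction modulo $q$ is injective on integer points. Hence
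$d_{\rm TV}(Y_i,Y_i+z)\le\frac12$. Lemma \ref{L:amplify} now gives (2), because
$2e^{-\eps^2T/200}\le2e^{-B^2/200}\le\delta/2$.
\end{proof}

\subsection{Construction of the sketch}\label{S:sketch}

We first treat the one-way broadcasting protocols of \cite{HLY}, which are more
general than streaming algorithms. There are $k+1$ players, and player $j$ holds
$y_j\in\Z^n$. For $j=1,\dots,k$ in turn, player $j$ announces a message
\[
m_j=F_j(m_1,\dots,m_{j-1},y_j)\in\{1,\dots,s\}.
\]
The last player then outputs $F_{k+1}(m_1,\dots,m_k,y_{k+1})\in\cY$. The maps $F_j$
may be chosen at random, independently of the inputs. For $x\in\cX_M$, let $\Pi(x)$
be the output when $y_1,\dots,y_k$ are independent with distribution $\gamma$ and
$y_{k+1}=x-y_1-\cdots-y_k$.

\begin{theorem}\label{T:protocol}
For each such protocol there is a linear sketch $(\phi,g)$ of size at most
$(1+\eps)s$ such that for all $x\in\cX_M$ and $E\subset\cY$
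\[
\PP\big(g(\phi(x))\in E\big)\le(1+\eps)\,\PP\big(\Pi(x)\in E\big)+\delta .
\]
\end{theorem}

\begin{proof}
By conditioning we may assume that the maps $F_j$ are fixed. Draw $y_1,\dots,y_k$
and let ${\mathbf m}=(m_1,\dots,m_k)$ be the transcript. Its distribution does not
involve $x$. Put
\[
S_j=\{y\colon F_j(m_1,\dots,m_{j-1},y)=m_j\}.
\]
The event that the transcript equals ${\mathbf m}$ is the product event
$S_1\times\cdots\times S_k$. Given ${\mathbf m}$, the $y_j$ are therefore
independent, with distributions $\mu_j=\gamma(\,\cdot\mid S_j)$.

Let $A=(1+\eps/2)s$, and call $j$ \emph{heavy} if $\gamma(S_j)\ge1/A$. In that case
$\mu_j\le A\gamma$. Given $m_1,\dots,m_{j-1}$, the messages of probability less than
$1/A$ have total probability at most $s/A$. So $j$ is heavy with conditional
probability at least $1-s/A\ge\eps/3$. The number of heavy indices thus
stochastically dominates a binomial variable with parameters $(k,\eps/3)$. It is at
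least $\eps k/6\ge\ell$, except with probability at most $e^{-\eps k/24}\le\delta/2$.

If there are at least $\ell$ heavy indices, let $\Lambda$ be given by Proposition
\ref{P:invariance}. Otherwise let $\Lambda=\Z^n$. In both cases
\[
[\Z^n:\Lambda]\le(1+\eps/3)(1+\eps/2)s\le(1+\eps)s .
\]
Let $\phi\colon\Z^n\to\Z^n/\Lambda$ be the quotient map. In each coset which meets
$\cX_M$ choose a representative $x'\in\cX_M$. Draw a fresh vector $Y$ from
$\mu_1*\cdots*\mu_k$ and set
\[
g(x'+\Lambda)=F_{k+1}({\mathbf m},x'-Y).
\]
On the remaining cosets define $g$ arbitrarily. The pair $(\phi,g)$ is random through
${\mathbf m}$ and $Y$.

Fix $x$, $E$ and a transcript with at least $\ell$ heavy indices. Let $F(y)$ be the
indicator of the condition $F_{k+1}({\mathbf m},x-y)\in E$. If $x'$ represents the
coset of $x$, then $z=x-x'$ lies in $\Lambda\cap\cX_{2M}$, and
\[
\PP\big(g(\phi(x))\in E\mid{\mathbf m}\big)=\E F(Y+z),\qquad
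\PP\big(\Pi(x)\in E\mid{\mathbf m}\big)=\E F(Y).
\]
We apply part (2) of Proposition \ref{P:invariance} and average over ${\mathbf m}$. The
other transcripts contribute at most $\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The stream $w_x$ consists of $k+1$ blocks. For $j\le k$, block $j$ inserts a sample
$y_j$ from $\gamma$ and is padded to exactly $2Nn$ letters. The last block moves each
coordinate monotonically from its current value to that of $x$, and is padded so
that the total length is $L$. There is room for this, since
$2Nnk+n(2Nk+M)\le B^{61}$.

Let player $j$ run the algorithm on block $j$ and announce its state, and let the last
player produce its output. This is a protocol with $s$ messages, and $\Pi(x)$ is the
output on $w_x$. Theorem \ref{T:protocol} gives (1).

For (2), take $E=\cY\setminus f(x)$. If $x$ is nonnegative, then so is the frequency
vector of every prefix of $w_x$, which gives the second assertion in (2). In the
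situation of (3), the expected number of $x\in\cX_M$ on which $(\phi,g)$ errs is at most
$(2M+1)^n\delta<1$.
\end{proof}

\begin{remark}\label{R:consequences}
Suppose that several players hold integer vectors whose sum lies in $\cX_M$. Each can
send the image of her vector under $\phi$ to a referee. So a lower bound on the message
length of public-coin simultaneous protocols, for any number of players, holds for
streams of polynomial length with a loss of one bit and the change of error in Theorem
\ref{T:main}.

If random bits are to be charged, Newman's sampling argument \cite{Newman} reduces the
sketch for a given problem to a list of $O(\eps^{-2}n\log(2M))$ fixed pairs $(\phi,g)$,
at the cost of an additional error $\eps$. Storing the index of the pair takes
$O(\log(n/\eps)+\log\log(4M))$ bits.
\end{remark}

The next two examples show that Theorem \ref{T:main} is optimal up to the degree of the
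polynomial in $1/\eps$ and $M$.

\begin{example}\label{E:parity}
\emph{The factor $1+\eps$ cannot be removed.} Let $M=4n$, and consider the problem of
computing $x\bmod2$. Suppose that $2^n\ge20(L+1)$, and fix $H\subset(\Z/2\Z)^n$ with
\[
|H|=s=\Big\lceil\Big(1-\frac1{10(L+1)}\Big)2^n\Big\rceil .
\]
The algorithm draws a uniform $v\in(\Z/2\Z)^n$ and stores the sum of $v$ and the current
frequency vector modulo $2$, as long as this sum stays in $H$. Its error is at most
$\frac1{10}$.

Now let $(\phi,g)$ be a fixed pair with $|G|<2^n$. Two vectors of $\{0,1\}^n$ have the
same image, so $\ker\phi$ contains a nonzero $z\in\{0,\pm1\}^n$. The set of $x\in\cX_M$
on which the pair is correct is disjoint from its translate by $z$, and both sets lie in
$\cX_{M+1}$. Its density in $\cX_M$ is therefore at most $\frac12e^{n/M}<\frac23$. Hence
every sketch with error $\frac13$ has size at least
$2^n\ge\big(1+\frac1{20(L+1)}\big)s$. A loss factor $1+\eps$ thus requires
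$L=\Omega(1/\eps)$.
\end{example}

\begin{example}\label{E:counter}
\emph{Length of order $M^2$ is necessary, even for $n=1$.} Consider the problem of
estimating $x$ within $M/4$. Let $M\le L\le M^2/160$ and $u=\lfloor M^2/(160L)\rfloor$.
Pass each update to a counter with probability $1/u$. Then $u$ times the counter has mean
$x$ and variance at most $Lu$, so it is within $M/4$ of $x$ with probability at least
$\frac9{10}$. It suffices to store the counter modulo $2\lceil5M/(4u)\rceil+1$, which takes
$O(L/M)$ states.

On the other hand, a pair $(\phi,g)$ with kernel $h\Z$ and $h\le M/2$ is correct on at most
$h\big(\frac M{2h}+1\big)\le M$ of the $2M+1$ inputs. So a sketch with error $\frac13$ has
size greater than $M/2$. If $L=o(M^2)$, the ratio of the two sizes is unbounded.
\end{example}

\subsection{An application of linearization: the second frequency moment}
\label{S:F2}

Fix $0<\eta<1$. The problem is to output a number between $(1-\eta)|x|^2$ and
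$(1+\eta)|x|^2$. Put $\kappa=(1+\eta)/(1-\eta)$, and let $\chi_j^2$ be a chi-square
variable with $j$ degrees of freedom. Define
\[
p_0(\kappa)=0,\qquad
p_j(\kappa)=\sup_{t>0}\PP\big(t\le\chi_j^2\le\kappa t\big)\quad(j\ge1).
\]
Then $p_j(\kappa)\to1$ as $j\to\infty$. We fix $0<\delta_0<1$ such that $1-\delta_0$ is not
one of the countably many numbers $p_j(\kappa)$, and set
\[
r=\min\{j\colon p_j(\kappa)>1-\delta_0\}.
\]

\begin{theorem}\label{T:F2}
There are integers $C$ and $n_0$, depending only on $\eta$ and $\delta_0$, such that for
all $n\ge n_0$ and $M\ge1$:
\begin{enumerate}
\item The problem is solved with error $\delta_0$ by a linear sketch of size at most
$n^CM^r$.
\item Every algorithm which solves it with error $\delta_0$ on streams of length $(nM)^C$
has at least $n^{-C}M^r$ states.
\end{enumerate}
\end{theorem}

Part (1) is the usual Gaussian sketch. In part (2) we pass from integer measurements to
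real ones by Gaussian smoothing \cite{MR}, as is done up to constant factors in
\cite{GLWYZ}. We then use the classical argument that a nearly flat prior is least
favorable for a location parameter.

\begin{proof}[Proof of (1):]
Choose $t,\zeta>0$ such that
\[
\PP\Big(\sqrt t+\zeta\le\sqrt{\chi_r^2}\le\sqrt{\kappa t}-\zeta\Big)\ge1-\delta_0 .
\]
Let $\Xi$ be an $r\times n$ matrix of independent standard Gaussians, and let $\Phi$ be
$n\Xi$ rounded entrywise to integers. For large $n$ we have
$|\Phi x-n\Xi x|\le\frac12\sqrt{rn}\,|x|\le\zeta n|x|$. For $x\ne0$, the ratio
$|\Xi x|^2/|x|^2$ is distributed as $\chi_r^2$. So with probability at least $1-\delta_0$
\[
tn^2|x|^2\le|\Phi x|^2\le\kappa tn^2|x|^2 .
\]
On this event $|\Phi x|\le n^2M$ for large $n$, and $\Phi x$ is determined by its residue
modulo $2n^2M+1$. The sketch stores this residue and outputs $(1-\eta)|\Phi x|^2/(tn^2)$.
\end{proof}

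\begin{proof}[Proof of (2):]
We may assume that $M\ge n^3$. For each $j\ge1$ the variable $\ln\chi_j^2$ has a bounded
density. So we can choose $\kappa'>\kappa$ and $\zeta>0$ with
\begin{equation}\label{margin}
p_j(\kappa')\le1-\delta_0-8\zeta\qquad(0\le j<r).
\end{equation}
Choose $w_0>0$ with $\PP(|\ln\chi_j^2|>w_0)\le\zeta$ for $1\le j<r$, and put
$H=\max\{2w_0,\ln\kappa'\}/\zeta$. These constants depend only on $\eta$ and $\delta_0$.

Suppose that the algorithm has $s$ states. If $C$ is large, Theorem \ref{T:main} with
$\eps=\delta=\zeta$ gives a sketch of size at most $2s$ and error at most
$\delta_0+2\zeta$.

Let $\sigma_0=e^{-H/2}M/n$, and choose $\sigma\in[\sigma_0,M/n]$ so that $\ln\sigma^2$ is
uniformly distributed on an interval of length $H$. Let $\xi$ be $\sigma$ times an
independent standard Gaussian vector in $\R^n$, and let $x$ be the nearest integer point to
$\xi$. Put $\lambda=\sqrt{\kappa'/\kappa}$. For large $n$, with probability at least
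$1-\zeta$ we have
\[
x\in\cX_M\qquad\text{and}\qquad\lambda^{-1}\le\frac{|x|^2}{n\sigma^2}\le\lambda .
\]
On this event a correct output determines an interval of length $\ln\kappa'$ which contains
$\ln\sigma^2$. By averaging we can fix a pair $(\phi,g)$ for which the interval contains
$\ln\sigma^2$ with probability at least $1-\delta_0-3\zeta$. Let $\Lambda=\ker\phi$.

Put $a=\sqrt{n+\ln(1/\zeta)}$ and $b=\sigma_0/a$. For large $n$ we have $b\ge M/n^2\ge1$. Let
$U$ minimize $b^{-\dim U}\covol(\Lambda\cap U)$ over all $\Lambda$-subspaces, and let
$j=n-\dim U$. A lattice of integer vectors has covolume at least $1$. Comparing $U$ with
$\R^n$ therefore gives
\begin{equation}\label{size}
2s\ge\covol\Lambda\ge b^j .
\end{equation}
By \eqref{cut} and minimality, the nonzero vectors of $(\Lambda\cap U)^*$ have length at least
$1/b$. It remains to prove that $j\ge r$.

Write $\xi=\xi'+\xi''$ with $\xi'\in U$ and $\xi''\in U^\perp$. Rounding commutes with integer
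translations. So $\phi(x)$ is a function of $\xi''$ and of the class of $\xi'$ in the torus
$U/(\Lambda\cap U)$. Given $\sigma$, these two are independent. By Poisson summation and Lemma
\ref{L:sparse}, the density of the class of $\xi'$ with respect to the uniform distribution
differs from $1$ by at most
\[
\rho\big(\sqrt{2\pi}\,\sigma(\Lambda\cap U)^*\big)-1\le\zeta .
\]
We may thus replace that class by an independent uniform point, losing at most $\zeta$ in the
probability of success. If $j=0$, the interval is now independent of $\sigma$, and
$1-\delta_0-4\zeta\le(\ln\kappa')/H\le\zeta$. This contradicts \eqref{margin}.

Suppose that $1\le j<r$. The direction of $\xi''$ is independent of $(\sigma,|\xi''|)$. Fix
this direction and the uniform point at favorable values. We obtain an interval $I(V)$ of length
$\ln\kappa'$, depending only on
\[
V=\ln|\xi''|^2=\ln\sigma^2+\ln\chi_j^2,
\]
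which contains $\ln\sigma^2$ with probability at least $1-\delta_0-4\zeta$. Let $h$ be the
density of $\ln\chi_j^2$. On the event $|\ln\chi_j^2|\le w_0$, the variable $V$ lies in a fixed
interval $I_0$ of length $H+2w_0$. Hence
\[
\PP\big(\ln\sigma^2\in I(V)\big)
\le\zeta+\frac1H\int_{I_0}\int_{I(v)}h(v-t)\,dt\,dv
\le\zeta+\frac{H+2w_0}H\,p_j(\kappa')\le p_j(\kappa')+2\zeta .
\]
This again contradicts \eqref{margin}. Thus $j\ge r$, and \eqref{size} gives
$2s\ge(M/n^2)^r$.
\end{proof}

\begin{remark}
Let $z$ be the number which the modulus of a standard Gaussian exceeds with probability
$\delta_0$. The central limit theorem for $\ln\chi_j^2$ shows that $r\sim2z^2/\eta^2$ as
$\eta\to0$. For $\delta_0=\frac13$ the constant $2z^2$ is about $1.87$. By Remark
\ref{R:consequences}, and since $p_r(\kappa)>1-\delta_0$ strictly, the leading term $r\log M$
is unchanged if random bits are charged.
\end{remark}

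\begin{thebibliography}{99}

\bibitem{AHLW} Y.~Ai, W.~Hu, Y.~Li and D.~P.~Woodruff, \emph{New characterizations in
turnstile streams with applications}, 31st Conference on Computational Complexity, LIPIcs
\textbf{50} (2016), 20:1--20:22.

\bibitem{AMS} N.~Alon, Y.~Matias and M.~Szegedy, \emph{The space complexity of approximating
the frequency moments}, J. Comput. System Sci. \textbf{58} (1999), 137--147.

\bibitem{Banaszczyk} W.~Banaszczyk, \emph{New bounds in some transference theorems in the
geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem{BGK} M.~Burr, S.~Gao and F.~Knoll, \emph{Optimal bounds for Johnson--Lindenstrauss
transformations}, J. Mach. Learn. Res. \textbf{19} (2018).

\bibitem{Chang} M.-C.~Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J.
\textbf{113} (2002), 399--419.

\bibitem{Ganguly} S.~Ganguly, \emph{Lower bounds on frequency estimation of data streams},
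Computer Science Symposium in Russia, 2008.

\bibitem{Grayson} D.~R.~Grayson, \emph{Reduction theory using semistability}, Comment. Math.
Helv. \textbf{59} (1984), 600--634.

\bibitem{GLWYZ} E.~Gribelyuk, H.~Lin, D.~P.~Woodruff, H.~Yu and S.~Zhou, \emph{Lifting linear
sketches: optimal lower bounds and adversarial robustness}, 57th ACM Symposium on Theory of
Computing, 2025.

\bibitem{HLY} K.~Hosseini, S.~Lovett and G.~Yaroslavtsev, \emph{Optimality of linear sketching
under modular updates}, 34th Computational Complexity Conference, 2019; arXiv:1809.09063.

\bibitem{JW} T.~S.~Jayram and D.~P.~Woodruff, \emph{Optimal bounds for Johnson--Lindenstrauss
transforms and streaming problems with subconstant error}, ACM Trans. Algorithms \textbf{9}
(2013).

\bibitem{JLY} C.~Jiang, Y.~Liu and H.~Yu, \emph{Turnstile streaming algorithms might (still) as
well be linear sketches, for polynomial-length streams}, arXiv:2604.22052 (2026).

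\bibitem{KP} J.~Kallaugher and E.~Price, \emph{Separations and equivalences between turnstile
streaming and linear sketching}, 52nd ACM Symposium on Theory of Computing, 2020;
arXiv:1905.02358.

\bibitem{KNW} D.~M.~Kane, J.~Nelson and D.~P.~Woodruff, \emph{On the exact space complexity of
sketching and streaming small norms}, 21st ACM-SIAM Symposium on Discrete Algorithms, 2010.

\bibitem{KMSY} S.~Kannan, E.~Mossel, S.~Sanyal and G.~Yaroslavtsev, \emph{Linear sketching over
$\mathbb F_2$}, 33rd Computational Complexity Conference, 2018.

\bibitem{LNW} Y.~Li, H.~L.~Nguyen and D.~P.~Woodruff, \emph{Turnstile streaming algorithms might
as well be linear sketches}, 46th ACM Symposium on Theory of Computing, 2014.

\bibitem{McDonald} D.~R.~McDonald, \emph{On local limit theorem for integer-valued random
variables}, Theory Probab. Appl. \textbf{24} (1979), 613--619.

\bibitem{MR} D.~Micciancio and O.~Regev, \emph{Worst-case to average-case reductions based on
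Gaussian measures}, SIAM J. Comput. \textbf{37} (2007), 267--302.

\bibitem{Newman} I.~Newman, \emph{Private vs.\ common random bits in communication complexity},
Inform. Process. Lett. \textbf{39} (1991), 67--71.

\bibitem{RS} O.~Regev and N.~Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of
Math. (2) \textbf{199} (2024), 1--49.

\bibitem{Stuhler} U.~Stuhler, \emph{Eine Bemerkung zur Reduktionstheorie quadratischer Formen},
Arch. Math. (Basel) \textbf{27} (1976), 604--610.

\end{thebibliography}

\end{document}
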